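\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
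\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\pfstep}[1]{\smallskip$\bullet$\ \underline{\textit{#1}}}

\begin{document}

\title[The continuum limit of the glasma]{The continuum limit of the McLerran--Venugopalan glasma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L71, Secondary 70S15, 35R60, 81V05}

\begin{abstract}
We construct the glasma, the boost invariant Yang--Mills field created in the collision of two null sheets of white noise color charge, without an ultraviolet cutoff. The initial data have infinite energy density. We show that the regularized solutions nevertheless converge, globally in proper time and without renormalization, to a field whose local energy has finite moments of all orders at every positive proper time $\tau$. The gauge group and the strength of the sources are arbitrary. We also prove that the energy density diverges like $\log^2\tau$ as $\tau\to0$, and for homogeneous sources we compute its mean up to an error $O(\tau^{1-})$. This confirms predictions made by Lappi in 2006. For nuclei of finite size, we prove that the field streams freely at late times, with finite and positive energy per unit rapidity.

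The main step is a deterministic global well-posedness theorem for data at $\tau=0$ with curvature in $H^{-\delta}_\loc$, $\delta<\frac12$. This range is optimal up to the endpoint.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{SI}

In this paper, we remove the ultraviolet cutoff from the standard classical model for the first instants of a high energy collision of nuclei. The model is a singular initial value problem for the Yang--Mills equations with random data of infinite energy. We treat the full nonlinear equations, for data of any size and for all times.

Let $G\subset U(N)$ be a compact connected Lie group. We equip its Lie algebra $\fg$ with the inner product $\la X,Y\ra=-2\tr(XY)$, fix an orthonormal basis $(T_a)$, and put $c_\fg=\sum_{a,b}|[T_a,T_b]|^2$; thus $c_\fg=N(N^2-1)$ for $G=SU(N)$. The nuclei move along the null hyperplanes $t=\pm x^3$ in Minkowski space. In the wedge $t>|x^3|$ between them, write $t=\tau\cosh\eta$, $x^3=\tau\sinh\eta$, and $x=(x^1,x^2)$, so that the metric is $-\dd\tau^2+\tau^2\dd\eta^2+\dd x^2$. A \emph{boost invariant connection} is a $\fg$-valued 1-form
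\begin{equation}
\label{EqIConn}
  \cA=A_\tau\,\dd\tau+\tau\Phi\,\dd\eta+A_i\,\dd x^i
\end{equation}
whose coefficients depend only on $(\tau,x)$. Latin indices $i,j,k,l$ are summed over $1,2$. With $D=\pa+[\cA,\cdot]$, the components of the curvature in an orthonormal frame are $\sF=(E,\Psi,B,\Pi)$, where
\[
  E_i=\pa_\tau A_i-D_iA_\tau,\quad \Psi_i=D_i\Phi,\quad B=\pa_1A_2-\pa_2A_1+[A_1,A_2],\quad \Pi=D_\tau\Phi+\tau^{-1}\Phi.
\]
The energy density and the longitudinal pressure are
\[
  e=\tfrac12|\sF|^2,\qquad p_L=\tfrac12\bigl(|E|^2+|\Psi|^2-|B|^2-|\Pi|^2\bigr).
\]
In the \emph{temporal gauge} $A_\tau=0$, a solution of the Yang--Mills equations which is regular at $\tau=0$ is determined by the values $A_0$, $\Pi_0$ of $A=(A_1,A_2)$ and $\Pi$ there (Lemma~\ref{LemmaEnergy}). We write $B_0$ for the curvature of $A_0$, and $\D_R$ for the disc $\{|x|<R\}$.

The McLerran--Venugopalan model \cite{MV,JKMW,KMW} prescribes these data as follows. Fix an infrared mass $m>0$ and bounded Lipschitz functions $\mu_1,\mu_2\geq0$ on $\R^2$, the profiles of the nuclei. Let $\xi^1(z),\xi^2(z)$, $0\leq z\leq1$, be independent cylindrical Wiener processes on $L^2(\R^2;\fg)$, defined on a probability space $\Omega$. The color charge density of nucleus $n$ is the white noise $\mu_n\pa_z\xi^n$, with $z$ the position across the sheet. Let $K$ be the Green's function of $m^2-\Delta$, and regularize it by
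\[
  \widehat{K_\eps}(k)=\frac{\varphi(\eps k)}{|k|^2+m^2},\qquad 0<\eps\leq1.
\]
Here $\varphi$ is any bounded, measurable, real, even, rapidly decaying function which is continuous at $0$ with $\varphi(0)=1$. This includes sharp momentum cutoffs and mollifiers. The \emph{Wilson lines} $U^n_\eps(z,x)\in G$ solve the Stratonovich equations
\begin{equation}
\label{EqIWilson}
  \dd_zU^n_\eps=(\circ\,\dd_zW^n_\eps)\,U^n_\eps,\qquad U_\eps^n|_{z=0}=1,\qquad W^n_\eps(z)=K_\eps*(\mu_n\xi^n(z)).
\end{equation}
In terms of the flat connections $\alpha^n_i=(U_\eps^n)^{-1}\pa_iU^n_\eps$ at $z=1$, the data are\footnote{The coupling constant $g$ has been scaled out: our $\mu_n$ is usually written $g^2\mu$, and the physical energy density is $g^{-2}e$. The sign of $\Pi_0$ depends on the orientation of the $x^3$-axis and plays no role.}
\begin{equation}
\label{EqIData}
  A_0=\alpha^1+\alpha^2,\qquad B_0=\epsilon_{ij}[\alpha^1_i,\alpha^2_j],\qquad \Pi_0=[\alpha^1_i,\alpha^2_i].
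\end{equation}
The resulting solution is called the \emph{glasma} \cite{LM}. As $\eps\to0$, the variance of $\alpha^n(x)$ diverges logarithmically, and the mean initial energy density diverges like $\log^2\eps$.

\begin{thm}[Continuum limit]
\label{ThmILimit}
For each $\eps>0$, the Yang--Mills equations with data \eqref{EqIData} almost surely have a unique regular solution in the temporal gauge on $[0,\infty)\times\R^2$. Let $\sF_\eps$ be its curvature. There is a random field $\sF\in C((0,\infty);L^2_\loc(\R^2))$, which does not depend on $\varphi$, such that
\[
  \lim_{\eps\to0}\EE\Bigl[\,\sup_{0<\tau\leq R}\bigl(\tau^\gamma\|\sF_\eps(\tau)-\sF(\tau)\|_{L^2(\D_R)}\bigr)^p\Bigr]=0
\]
for all $\gamma>0$ and $1\leq p,R<\infty$. The energy $\int_{\D_R}e(\tau,x)\,\dd x$ of $\sF$ has finite moments of all orders for every $\tau>0$. Almost surely, near each point with $\tau>0$, a continuous gauge transformation turns $\sF$ into the curvature of a solution of the Yang--Mills equations of class $C_\tau H^1_x\cap C^1_\tau L^2_x$.
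\end{thm}

The data \eqref{EqIData} also converge, as distributions (Proposition~\ref{PropData}), and we use the same letters for their limits. The linear Maxwell field with data $(B_0,\Pi_0)$ is given by averages over circles,
\begin{equation}
\label{EqIM}
  \cM_\tau(B_0,\Pi_0)(x)=\int_{\Sph^1}\bigl(-\epsilon_{ij}\omega_jB_0,\ \omega_i\Pi_0,\ B_0,\ \Pi_0\bigr)(x+\tau\omega)\,\dd\omega,
\end{equation}
where $\dd\omega$ has total mass $1$. It captures all of the singular behavior of $\sF$ at $\tau=0$.

\begin{thm}[Early times]
\label{ThmIEarly}
Let $\theta<1$ and $1\leq p,R<\infty$. The following hold for $0<\tau\leq\frac12$.
\begin{enumerate}
\item\label{ItLin} $\|\sF(\tau)-\cM_\tau(B_0,\Pi_0)\|_{L^p(\Omega;L^2(\D_R))}\leq C\tau^\theta$.
\item\label{ItLLN} For $f\in C_c^\infty(\R^2)$,
\[
  \Bigl\|\int f\,e(\tau)\,\dd x-\frac{c_\fg}{8\pi^2}\log^2\tau\int f\mu_1^2\mu_2^2\,\dd x\Bigr\|_{L^p(\Omega)}\leq C|\log\tau|.
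\]
\item\label{ItMean} If $\mu_1,\mu_2$ are constant, then, with $\gamma_{\rm E}$ denoting Euler's constant,
\[
  \EE\,e(\tau)=\frac{c_\fg\mu_1^2\mu_2^2}{8\pi^2}\Bigl[\Bigl(\log\frac{2}{m\tau}-\gamma_{\rm E}\Bigr)^2+\frac{\pi^2+3}{12}\Bigr]+O(\tau^\theta).
\]
\end{enumerate}
\end{thm}

For nuclei of finite size we can also describe the opposite regime. Let $\cE(\tau)=\int_{\R^2}e(\tau,x)\,\dd x$, so that $\tau\cE(\tau)$ is the energy per unit rapidity.

\begin{thm}[Free streaming at late times]
\label{ThmILate}
Suppose that $G$ is nonabelian, that $\mu_1,\mu_2$ have compact support, and that $\mu_1\mu_2\not\equiv0$. Almost surely there is $\cE_\infty\in(0,\infty)$ such that, as $\tau\to\infty$,
\[
  \tau\cE(\tau)=\cE_\infty+O\Bigl(\sqrt{\tau^{-1}\log\tau}\Bigr),\qquad
  \frac{1}{\cE(\tau)}\int|p_L(\tau,x)|\,\dd x=O\Bigl(\sqrt{\tau^{-1}\log\tau}\Bigr).
\]
The implicit constants are random.
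\end{thm}

\begin{rmk}[Scope]
We regularize the sources and keep the field equations in the continuum; convergence of lattice discretizations of the equations is not addressed. Boost invariance and the matching conditions \eqref{EqIData} are taken as the definition of the model. Theorem~\ref{ThmILate} concerns times which are large compared to the size of the nuclei, and gives no information on late times for constant $\mu_n$.
\end{rmk}

\subsection{Prior work on the glasma and on rough Yang--Mills fields}
\label{SsIPrior}

The conditions \eqref{EqIData} were derived by Kovner, McLerran, and Weigert \cite{KMW}, who solved the equations to lowest order in the sources by means of Bessel functions. Krasnitz and Venugopalan \cite{KV} solved the nonlinear equations numerically, and such simulations now supply initial conditions for much of heavy ion phenomenology \cite{STV}. The formal power series in $\tau$ \cite{CFKL} cannot be used to define the field without a cutoff, since its terms are ultraviolet divergent \cite{FFH}.

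Lappi \cite{Lappi} argued that the energy density has a finite limit at each $\tau>0$ when the cutoff is removed, and that this limit behaves like $\log^2\tau$ near $\tau=0$. His evidence was lattice computations and the lowest order solution; see also Kovchegov \cite{Kov}. Later analytic work combines the nonlinear data \eqref{EqIData} with \emph{linear} evolution. This approximation was studied by Fujii, Fukushima, and Hidaka \cite{FFH}, and by Guerrero-Rodr\'iguez and Lappi \cite{GL}, who point out that it depends on the gauge. Most recently, Robicheaux and Fries \cite{RF} computed the mean stress tensor of the linear evolution in closed form, including its late time behavior. The use of circular averages for such computations is taken from \cite{GL,RF}. None of these works bounds the nonlinear corrections, and we know of no earlier proof that the continuum limit exists. Theorems~\ref{ThmILimit} and \ref{ThmIEarly} establish Lappi's predictions, and Theorem~\ref{ThmIEarly}\eqref{ItLin} is an error estimate for the linear approximation.

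The Cauchy problem for the Yang--Mills equations is globally well-posed for regular data, by Ginibre--Velo \cite{GV} in $2+1$ and Eardley--Moncrief \cite{EM} in $3+1$ dimensions, and for finite energy data by Klainerman--Machedon \cite{KM}. These results do not cover \eqref{EqIData}: the equations are singular at $\tau=0$, and the limiting connection $A_0$ is not a function. The study of nonlinear waves with rough random data \cite{BT} has been extended to abelian gauge fields by Krieger--L\"uhrmann--Staffilani \cite{KLS} and, for stochastic forcing, by Bringmann--Rodnianski \cite{BR}.

\subsection{The singular initial value problem}
\label{SsIDet}

The limits of the $\alpha^n$ have H\"older regularity just below $0$, and at this regularity the curvature is not a continuous function of the connection. As in rough path theory \cite{Lyons} and in \cite{DPD}, we therefore include the ill-defined quantity in the data. For $0<\beta<\delta<\frac12$ and $d=(A_0,B_0,\Pi_0)$, put
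\[
  \|d\|_R=\|A_0\|_{C^{-\beta}(\D_R)}+\|B_0\|_{H^{-\delta}(\D_R)}+\|\Pi_0\|_{H^{-\delta}(\D_R)}.
\]
By \emph{smooth data} we mean smooth triples in which $B_0$ is the curvature of $A_0$. Their closure with respect to these seminorms is a complete separable metric space $\cD^{\beta,\delta}$.

\begin{thm}[Global well-posedness for rough data]
\label{ThmIDet}
Let $0<\beta<\delta<\gamma<\frac12$.
\begin{enumerate}
\item For smooth data there is a unique regular solution in the temporal gauge on $[0,\infty)\times\R^2$.
\item The map $d\mapsto\tau^\gamma\sF$ extends to a continuous map $\cD^{\beta,\delta}\to C([0,\infty);L^2_\loc)$. For $R\geq1$ and $0<\tau\leq R$,
\begin{equation}
\label{EqIDet}
  \tau^\gamma\|\sF(\tau)\|_{L^2(\D_R)}+\tau^{4\gamma-1}\|\sF(\tau)-\cM_\tau(B_0,\Pi_0)\|_{L^2(\D_R)}\leq C_R\bigl(1+\|d\|_{2R+1}\bigr)^C.
\end{equation}
\item\label{ItDetGauge} Let $\cA_n$ be the solutions for a sequence of smooth data which converges in $\cD^{\beta,\delta}$. Near each point with $\tau>0$ there are uniformly convergent smooth gauge transformations $g_n$ such that $g_n\cdot\cA_n$ converges in $C_\tau H^1_x\cap C^1_\tau L^2_x$. The limit solves the Yang--Mills equations in the sense of distributions.
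\end{enumerate}
\end{thm}

Here $g\cdot\cA=g\cA g^{-1}-(\dd g)g^{-1}$. The theorem is false for $\delta>\frac12$, even for $G=U(1)$: by \eqref{EqMSymbol} below, compactly supported data then yield finite energy at $\tau>0$ only if $B_0,\Pi_0\in H^{-1/2}$.

The singularity of the equations at $\tau=0$ works in our favor. The function $\tau$ is the square root of the product of the defining functions $t\pm x^3$ of the two null hyperplanes. On boost invariant functions, $\tau^2\Box$ is the nondegenerate expression $-(\tau\pa_\tau)^2+\tau^2\Delta$ in the vector fields $\tau\pa_\tau$ and $\tau\pa_i$. A mode of frequency $k$ is frozen until $\tau\sim|k|^{-1}$ and then decays like $(\tau|k|)^{-1/2}$. One can thus gain $\gamma\leq\frac12$ derivatives at the cost of a factor $\tau^{-\gamma}$. A Coulomb gauge, which we construct for distributional connections,\footnote{The transverse Coulomb gauge at $\tau=0$ is used in the approximate treatments \cite{BLM,GL}. For gauge fixing of distributional connections in Euclidean Yang--Mills theory, see \cite{Chevyrev}.} puts the initial potential in $H^{1-\delta}$. For $\gamma>\delta$, the potential at time $\tau$ then lies in the algebra $H^{1+\gamma-\delta}$, and the nonlinearity has size $\tau^{-2\gamma}$, which is integrable precisely when $\gamma<\frac12$. Once the energy is finite, we continue the solution using local Coulomb gauges \cite{Uhlenbeck} and patching in the temporal gauge, a strategy going back to \cite{KM}; see also \cite{OT}.

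\subsection{Outline of the paper}

The field equations and basic estimates are collected in \S\ref{SE}. We solve the equations near $\tau=0$ in \S\ref{SL} and prove Theorem~\ref{ThmIDet} in \S\ref{SG}. The random data are analyzed in \S\ref{SW}, which ends with the proof of Theorem~\ref{ThmILimit}. Theorems~\ref{ThmIEarly} and \ref{ThmILate} are proved in \S\ref{SA} and \S\ref{SF}.

\section{Boost invariant Yang--Mills fields}
\label{SE}

We write the equations as a first order system for the curvature in \S\ref{SsEF}, and as a system of wave equations for the connection in \S\ref{SsEL}. Function spaces are discussed in \S\ref{SsES}. Throughout, $u=(A_1,A_2,A_\tau,\Phi)$ denotes the coefficients of \eqref{EqIConn}.

\subsection{Field equations and conservation laws}
\label{SsEF}

The Yang--Mills equations and the Bianchi identities consist of the evolution equations
\begin{equation}
\label{EqYM}
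\begin{aligned}
  (D_\tau+\tau^{-1})E_i&=-\epsilon_{ij}D_jB-[\Phi,\Psi_i], &\qquad D_\tau B&=\epsilon_{ij}D_iE_j,\\
  (D_\tau+\tau^{-1})\Psi_i&=D_i\Pi+[E_i,\Phi], & D_\tau\Pi&=D_i\Psi_i,
\end{aligned}
\end{equation}
and the Gauss law $D_iE_i+[\Phi,\Pi]=0$. They are invariant under the rescaling
\begin{equation}
\label{EqScale}
  u(\tau,x)\mapsto\lambda u(\lambda\tau,x_0+\lambda x),\qquad \sF(\tau,x)\mapsto\lambda^2\sF(\lambda\tau,x_0+\lambda x).
\end{equation}
Conservation of the stress-energy tensor takes the form
\begin{equation}
\label{EqCons}
  \pa_\tau e+\pa_jS_j=-\tau^{-1}(e+p_L),\qquad \pa_\tau(\tau S_i)+\tau\pa_jT_{ij}=0,
\end{equation}
where
\[
  S_j=\epsilon_{ij}\la E_i,B\ra-\la\Psi_j,\Pi\ra,\qquad
  T_{ij}=\la\Psi_i,\Psi_j\ra-\la E_i,E_j\ra+\delta_{ij}\bigl(e-|\Psi|^2\bigr).
\]
Note that $T_{ii}=e-p_L$. Moreover $|S|^2\leq(|E|^2+|\Psi|^2)(|B|^2+|\Pi|^2)$ by Cauchy--Schwarz, that is,
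\begin{equation}
\label{EqDominant}
  |S|^2+p_L^2\leq e^2.
\end{equation}

Let $\cL=\pa_\tau+\cdots$ be the linear operator obtained from \eqref{EqYM} by dropping all commutators, including those in $D$. Thus solutions satisfy $|\cL\sF|\leq C|u||\sF|$. The operator \eqref{EqIM} is built from the Fourier multipliers $J_0(\tau|k|)$ and $iJ_1(\tau|k|)k_j/|k|$, and $\cL\cM_\tau=0$ by the recurrence relations for Bessel functions. Furthermore,
\begin{equation}
\label{EqMSymbol}
  |\widehat{\cM_\tau f}(k)|^2=(J_0^2+J_1^2)(\tau|k|)\,|\hat f(k)|^2\asymp\la\tau k\ra^{-1}|\hat f(k)|^2.
\end{equation}
Hence $\cM_\tau\colon H^{-s}\to L^2$ has norm at most $C(1+\tau^{-s})$ for $0\leq s\leq\frac12$.

\begin{definition}[Regular connections; states]
A boost invariant connection is \emph{regular} if it is smooth in $\tau>0$, if $u$, $\pa_\tau u$ and all their $x$-derivatives are continuous down to $\tau=0$, and if $A_\tau=\Phi=0$ at $\tau=0$. Its \emph{state} at time $\tau$ is $(A,\Phi,E,\Pi)(\tau,\cdot)$.
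\end{definition}

For a regular solution, $\sF$ is continuous down to $\tau=0$, and $E=\Psi=0$ there by \eqref{EqYM}. If $h$ solves $\pa_\tau h=hA_\tau$ with $h=1$ at the initial time, then $h\cdot\cA$ is a regular solution in the temporal gauge with the same initial state. For two connections, $\pa_\tau(hh'^{-1})=h(A_\tau-A'_\tau)h'^{-1}$, and therefore
\begin{equation}
\label{EqH}
  \|h-h'\|_{L^\infty}\leq C\|A_\tau-A'_\tau\|_{L^1_\tau L^\infty_x}.
\end{equation}
In the temporal gauge we have
\begin{equation}
\label{EqTemporal}
  \pa_\tau A_i=E_i,\qquad \pa_\tau(\tau\Phi)=\tau\Pi.
\end{equation}

\begin{lemma}[Energy inequality and uniqueness]
\label{LemmaEnergy}
Let $\cC=\{\tau_0\leq\tau\leq\tau_1,\ |x-x_0|\leq r-\tau\}$ with $\tau_0\geq0$, and denote its time slices by $\cC_\tau$.
\begin{enumerate}
\item For a regular solution on $\cC$, the norm $\|\sF\|_{L^2(\cC_\tau)}$ is nonincreasing in $\tau$.
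\item\label{ItEnergyLin} If $V$ is continuous on $\cC$ and smooth in $\tau>0$, then
\[
  \|V\|_{L^2(\cC_\tau)}\leq\|V\|_{L^2(\cC_{\tau_0})}+\int_{\tau_0}^\tau\|\cL V\|_{L^2(\cC_s)}\,\dd s.
\]
\item Two regular solutions on $\cC$ in the temporal gauge with the same state at $\tau_0$ coincide.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, integrate the first identity in \eqref{EqCons} and use \eqref{EqDominant}. The second part is the same computation for $\cL$. For the third, apply the second to the difference of the curvatures, estimate the differences of $A$ and $\Phi$ by \eqref{EqTemporal}, and use Gr\"onwall's inequality.
\end{proof}

In particular, temporal gauge solutions on overlapping cones with the same initial state can be patched together.

\subsection{The Lorenz gauge}
\label{SsEL}

Let $\cG=\nabla^\mu\cA_\mu=\pa_iA_i-(\pa_\tau+\tau^{-1})A_\tau$, and let $F$ be the curvature 2-form. The reduced Yang--Mills equations are
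\begin{equation}
\label{EqReduced0}
  D^\mu F_{\mu\nu}+D_\nu\cG=\nabla^\mu\nabla_\mu\cA_\nu+[\cA^\mu,\nabla_\mu\cA_\nu+F_{\mu\nu}]=0.
\end{equation}
The coefficients of $\cA$ with respect to the parallel 1-forms $\dd(t\pm x^3)$ are $\frac12e^{\mp\eta}(A_\tau\pm\Phi)$. Hence \eqref{EqReduced0} has the form
\begin{equation}
\label{EqReduced}
  Pu=N_2(u,\pa u)+N_3(u,u,u),\qquad \pa u:=(\pa_\tau u,\nabla_xu,\tau^{-1}A_\tau,\tau^{-1}\Phi),
\end{equation}
where $N_2,N_3$ are multilinear with constant coefficients, and
\[
  P=\operatorname{diag}(P_0,P_0,P_1,P_1),\qquad P_\nu=\pa_\tau^2+\tau^{-1}\pa_\tau-\nu^2\tau^{-2}-\Delta.
\]
Since $D^\nu D^\mu F_{\mu\nu}=0$ identically, smooth solutions of \eqref{EqReduced} satisfy $D^\nu D_\nu\cG=0$, that is,
\begin{equation}
\label{EqG}
  P_0\cG=2[\cA^\mu,\pa_\mu\cG]+[\cA^\mu,[\cA_\mu,\cG]].
\end{equation}

\begin{lemma}[Forward solutions from $\tau=0$]
\label{LemmaBessel}
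Let $\nu\in\{0,1\}$ and $s\in\R$, and put $\pa w=(\pa_\tau w,\nabla_xw,\nu\tau^{-1}w)$. Suppose $w\in C^\infty((0,1];H^\infty)$ and $w,\pa w\to0$ in $H^s$ as $\tau\to0$. Then
\begin{equation}
\label{EqBessel}
  \|w(\tau)\|_{H^s}+\|\pa w(\tau)\|_{H^s}\leq C\int_0^\tau\|P_\nu w\|_{H^s}\,\dd\tau',\qquad 0<\tau\leq1.
\end{equation}
\end{lemma}
\begin{proof}
We may take $s=0$. With $q=(\pa_\tau+\nu\tau^{-1})w$, we have
\[
  \frac12\frac{\dd}{\dd\tau}\bigl(\|q\|^2+\|\nabla_xw\|^2\bigr)=\la q,P_\nu w\ra-\frac{1-\nu}{\tau}\|q\|^2-\frac{\nu}{\tau}\|\nabla_xw\|^2.
\]
This bounds $q$ and $\nabla_xw$. The remaining terms are controlled using $\tau^\nu w=\int_0^\tau(\tau')^\nu q\,\dd\tau'$.
\end{proof}

The forward solution operator $P^{-1}$ is initially defined on smooth sources vanishing near $\tau=0$. By density it extends to $L^1([0,1];H^s)$, and $w=P^{-1}f$ satisfies $w,\pa w\in C([0,1];H^s)$ and \eqref{EqBessel}.

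\subsection{Function spaces}
\label{SsES}

We write $C^s=B^s_{\infty,\infty}$ for noninteger $s$; norms on discs are quotient norms. We use the following standard consequences of the paraproduct decomposition in two dimensions \cite[Chapter~2]{BCD}. Multiplication is continuous as a map
\begin{alignat}{2}
\label{EqP1}
  &C^a\times C^b\to C^b,\quad C^a\times H^b\to H^b, &\qquad& |b|<a,\\
\label{EqP2}
  &C^{-\beta}\times H^s\to H^{-\delta}, && 0<\beta<\min(s,\delta),\\
\label{EqP3}
  &H^{1+\sigma}\times H^\sigma\to H^\sigma,\quad (H^{\sigma+2/3})^3\to H^\sigma, && 0<\sigma<1.
\end{alignat}
In particular $C^{-\beta}_\loc\subset H^{-\delta}_\loc$. For $0<\lambda\leq1$, the map $f\mapsto f(x_0+\lambda\,\cdot)$ has norm $O(\lambda^{-\beta})$ on $C^{-\beta}$ and $O(\lambda^{-1-\delta})$ on $H^{-\delta}$.

\begin{rmk}[Regularity from translation invariance]
\label{RmkTransl}
Consider a smooth map from a ball around $0$ in one translation invariant Banach space of functions to another, and suppose it commutes with translations in $x$. Differentiating with respect to the translation parameter shows that, if all $x$-derivatives of the argument lie in the first space, then all $x$-derivatives of its image lie in the second. We apply this to maps produced by the implicit function theorem, which commute with translations by uniqueness.
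\end{rmk}

\section{Solvability near \texorpdfstring{$\tau=0$}{the collision}}
\label{SL}

In this section and the next, $0<\beta<\delta<\gamma<\frac12$ are fixed. We first improve the regularity of small data by a gauge transformation, and then solve the reduced equations. Large data are handled by scaling.

\subsection{A Coulomb gauge for distributional connections}

\begin{lemma}[Gauge fixing]
\label{LemmaCoulomb}
There is $\kappa_0>0$ such that to all smooth data with $\|d\|_4\leq\kappa_0$ one can assign a smooth map $g\colon\R^2\to G$ and $(a,\varpi)\in C_c^\infty(\R^2)$ with
\[
  a=g\cdot A_0,\qquad \varpi=\Ad(g)\Pi_0\qquad\text{on }\D_2.
\]
The map $d\mapsto(g-1,a,\varpi)\in C^{1-\beta}\times H^{1-\delta}\times H^{-\delta}$ vanishes at $d=0$ and is Lipschitz with respect to $\|\cdot\|_4$.
\end{lemma}
\begin{proof}
Let $\chi_1\in C_c^\infty(\D_4)$ be $1$ on $\D_3$, and regard $b=\chi_1A_0$ as a connection on the torus $(\R/10\mathbb Z)^2$. For $\fg$-valued $X$, consider
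\[
  (X,b)\mapsto\dv(e^X\cdot b)=\dv\Bigl(e^{\ad X}b-\frac{e^{\ad X}-1}{\ad X}\nabla X\Bigr).
\]
As $\beta<\frac12$, the Banach algebra $C^{1-\beta}$ acts on $C^{-\beta}$ by \eqref{EqP1}. So this is an analytic map $C_0^{1-\beta}\times C^{-\beta}\to C_0^{-1-\beta}$, where the subscript indicates mean zero. Its derivative in $X$ at $(0,0)$ is the isomorphism $-\Delta$. For small $b$, the implicit function theorem gives an analytic map $b\mapsto X(b)$ with $X(0)=0$ such that $\tilde A=g\cdot b$, $g=e^{X(b)}$, is divergence free. By Remark~\ref{RmkTransl}, $g$ is smooth. Both $g\in C^{1-\beta}$ and $\tilde A\in C^{-\beta}$ are Lipschitz functions of $d$, and in particular $\|\tilde A\|_{C^{-\beta}}\leq C\kappa_0$.

Let $\chi_2\in C_c^\infty(\D_3)$ be $1$ on $\D_2$, and set $a=\chi_2\tilde A$ and $\varpi=\chi_2\Ad(g)\Pi_0$. The claim for $\varpi$ follows from \eqref{EqP1}, since $\delta<1-\beta$. Next,
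\[
  \dv a=\nabla\chi_2\cdot\tilde A,\qquad \curl a=\epsilon_{ij}(\pa_i\chi_2)\tilde A_j+\chi_2\Ad(g)B_0-\chi_2[\tilde A_1,\tilde A_2].
\]
Apart from the commutator, all terms on the right, as well as $a$ itself, are Lipschitz functions of $d$ with values in $H^{-\delta}$. For two data $d,d'$, the commutator terms differ by $[\tilde A_1,a_2-a_2']+[a_1-a_1',\tilde A_2']$. Ellipticity of $(\dv,\curl)$ and \eqref{EqP2} thus give
\[
  \|a-a'\|_{H^{1-\delta}}\leq C\|d-d'\|_4+C\kappa_0\|a-a'\|_{H^{1-\delta}}.
\]
The left hand side is finite, so for small $\kappa_0$ the last term can be absorbed.
\end{proof}

\subsection{Local solutions}

The following notion of convergence is the one we shall propagate in time.

\begin{definition}[Gauge convergence]
\label{DefGC}
A sequence of smooth states $s_n$ on an open subset of $\R^2$ is \emph{gauge convergent} if, on a disc around each point, there are uniformly convergent smooth gauge transformations $g_n$ such that $g_n\cdot s_n$ converges in $H^1\times H^1\times L^2\times L^2$. A sequence of smooth connections on a subset of $\{\tau>0\}$ is \emph{gauge convergent} if, on a relative neighborhood of each point, there are such $g_n(\tau,x)$ for which $g_n\cdot\cA_n$ converges in $C_\tau H^1_x\cap C^1_\tau L^2_x$.
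\end{definition}

The states of a gauge convergent sequence of connections are gauge convergent at each time. Because the $g_n$ converge uniformly and $H^1\subset L^4$, gauge convergence implies that $\sF_n$ and $\Phi_n$ converge locally in $L^2$ and $L^4$, respectively, \emph{in the original gauge}. For connections, this holds locally uniformly in $\tau$.

\begin{prop}[Small data]
\label{PropLocal}
If $\kappa_0$ is small enough, then for smooth data with $\|d\|_4\leq\kappa_0$ there is a regular solution in the temporal gauge on $\{0\leq\tau\leq1,\ |x|\leq2-\tau\}$. For two such data, and $0<\tau\leq1$,
\begin{align}
\label{EqLocalLip}
  \|\sF(\tau)-\sF'(\tau)\|_{L^2(\D_1)}&\leq C\tau^{-\gamma}\|d-d'\|_4,\\
\label{EqLocalLin}
  \|\sF(\tau)-\cM_\tau(B_0,\Pi_0)\|_{L^2(\D_1)}&\leq C\tau^{1-4\gamma}.
\end{align}
If $(d_n)$ is a Cauchy sequence of such data, the solutions are gauge convergent on $(0,1]\times\D_1$.
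\end{prop}
\begin{proof}
Let $g,a,\varpi$ be as in Lemma~\ref{LemmaCoulomb}, and put $\sigma=\gamma-\delta$.

\pfstep{Solution of the reduced equations.} Let $\mathcal X$ be the space of all $u\in C((0,1];H^{1+\sigma})\cap C^1((0,1];H^\sigma)$ with finite norm
\[
  \|u\|_{\mathcal X}=\sup_{0<\tau\leq1}\bigl(\|u(\tau)\|_{H^\sigma}+\tau^\gamma\|\pa u(\tau)\|_{H^\sigma}\bigr).
\]
With $\Lambda=\sqrt{-\Delta}$, the function
\[
  u^{\rm lin}=\bigl(J_0(\tau\Lambda)a,\ \Lambda^{-1}J_1(\tau\Lambda)\dv a,\ \Lambda^{-1}J_1(\tau\Lambda)\varpi\bigr)
\]
is regular and satisfies $Pu^{\rm lin}=0$ and the Lorenz gauge condition. The functions $J_1(s)$, $J_1'(s)$, $J_1(s)/s$ and $J_0(s)$ are $O(\la s\ra^{-1/2})$. Hence $\pa u^{\rm lin}$ arises from $(\nabla a,\varpi)\in H^{-\delta}$ through multipliers bounded by $C\la\tau k\ra^{-1/2}\leq C\tau^{-\gamma}\la k\ra^{-\gamma}$. Since also $|k|^{-1}|J_1(\tau|k|)|\leq C\la k\ra^{-1}$, we get
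\[
  \|u^{\rm lin}\|_{\mathcal X}\leq C\bigl(\|a\|_{H^{1-\delta}}+\|\varpi\|_{H^{-\delta}}\bigr).
\]
By interpolation, $\|u(\tau)\|_{H^{\sigma+\theta}}\leq C\tau^{-\theta\gamma}\|u\|_{\mathcal X}$ for $0\leq\theta\leq1$. Using \eqref{EqP3} with $\theta=1$ and $\theta=\frac23$, we obtain
\[
  \|N_2(u,\pa v)(\tau)\|_{H^\sigma}+\|N_3(u,v,w)(\tau)\|_{H^\sigma}\leq C\tau^{-2\gamma}
\]
for $u,v,w$ in the unit ball of $\mathcal X$. Since $2\gamma<1$, the estimate \eqref{EqBessel} shows that $P^{-1}N_2$ and $P^{-1}N_3$ are bounded multilinear maps on $\mathcal X$. For small $\kappa_0$, the equation
\[
  u=u^{\rm lin}+P^{-1}\bigl(N_2(u,\pa u)+N_3(u,u,u)\bigr)
\]
thus has a unique small solution $u\in\mathcal X$. It is an analytic and Lipschitz function of $(a,\varpi)\in H^{1-\delta}\times H^{-\delta}$.

By Remark~\ref{RmkTransl}, all $x$-derivatives of $u$ lie in $\mathcal X$. So $N_2+N_3\in L^1([0,1];H^s)$ for all $s$, and $u-u^{\rm lin}$ and $\pa(u-u^{\rm lin})$ lie in $C([0,1];H^s)$ and vanish at $\tau=0$. Therefore $u$ defines a regular connection $\tilde\cA$, with $A=a$, $\Pi=\varpi$, and $\cG=0$ at $\tau=0$.

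\pfstep{The gauge condition.} The function $\pa_\tau\cG=\pa_i\pa_\tau A_i-P_1A_\tau-\Delta A_\tau$ is bounded in every $H^s$. Equation \eqref{EqG} then gives $\pa_\tau(\tau\pa_\tau\cG)=O(\tau)$, so $\pa_\tau\cG=O(\tau)$ in $H^s$. We can therefore apply Lemma~\ref{LemmaBessel} to $\cG$, and \eqref{EqG} together with Gr\"onwall's inequality yields $\cG=0$. Thus $\tilde\cA$ solves the Yang--Mills equations.

\pfstep{Return to the temporal gauge.} Let $\pa_\tau h=hA_\tau$ with $h|_{\tau=0}=1$. Then $\cA=(g^{-1}h)\cdot\tilde\cA$ is a regular solution in the temporal gauge with data $d$ on $\D_2$, and $\sF=\Ad(g^{-1}h)\tilde\sF$. We have
\begin{equation}
\label{EqLocalSize}
  \|u(\tau)\|_{L^\infty}+\|\tilde\sF(\tau)\|_{L^2}\leq C\tau^{-\gamma}\|u\|_{\mathcal X},
\end{equation}
and likewise for differences of two solutions. Together with \eqref{EqH} and Lemma~\ref{LemmaCoulomb}, this gives \eqref{EqLocalLip}. For a Cauchy sequence, $h_n^{-1}g_n$ converges uniformly and $u_n$ converges in $\mathcal X$, which proves gauge convergence.

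\pfstep{Comparison with the linear evolution.} Let $f=\chi_1(B_0,\Pi_0)$, with $\chi_1$ as in the proof of Lemma~\ref{LemmaCoulomb}. By \eqref{EqLocalSize} we have $\|\cL\tilde\sF(\tau)\|_{L^2}\leq C\tau^{-2\gamma}$ and $|h-1|\leq C\tau^{1-\gamma}$. Lemma~\ref{LemmaEnergy}\eqref{ItEnergyLin} thus implies
\[
  \|\Ad(h)\tilde\sF(\tau)-\cM_\tau\Ad(g)f\|_{L^2(\D_1)}\leq C\tau^{1-2\gamma}.
\]
It remains to estimate $[\cM_\tau,\Ad(g)]$. Since $g\in C^{1-\beta}$, formula \eqref{EqIM} shows that its norm on $L^2$ is $O(\tau^{1-\beta})$. By \eqref{EqMSymbol} and \eqref{EqP1}, its norm as a map $H^{-1/2}\to L^2$ is $O(\tau^{-1/2})$. Interpolation bounds its norm $H^{-\delta}\to L^2$ by $C\tau^{(1-\beta)(1-2\delta)-\delta}\leq C\tau^{1-4\gamma}$, and \eqref{EqLocalLin} follows.
\end{proof}

\begin{cor}[Large data]
\label{CorLocal}
There is $c>0$ with the following property. Let $R,M\geq1$ and $\tau_0=cM^{-2}$. For smooth data with $\|d\|_{R+1}\leq M$, there is a regular solution in the temporal gauge on $[0,\tau_0]\times\D_R$. The conclusions of Proposition~\ref{PropLocal} hold on $(0,\tau_0]\times\D_R$, with $\|\cdot\|_{R+1}$ in place of $\|\cdot\|_4$ and with constants $C_RM^C$.
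\end{cor}
\begin{proof}
Apply \eqref{EqScale} with $\lambda=\tau_0$ and $x_0\in\D_R$. The rescaled data have size at most $C\lambda^{1-\delta}M\leq C\sqrt c$ on $\D_4$, so Proposition~\ref{PropLocal} applies if $c$ is small. Scale back, patch using Lemma~\ref{LemmaEnergy}, and sum the estimates over $O(R^2\lambda^{-2})$ discs of radius $\lambda$ which cover $\D_R$.
\end{proof}

\section{Global continuation}
\label{SG}

At positive times, the local energy is finite and controlled by Lemma~\ref{LemmaEnergy}. We now show that this suffices to propagate both existence and gauge convergence.

\subsection{Local Coulomb gauges at finite energy}

We use Uhlenbeck's theorem \cite{Uhlenbeck} in the following form; see \cite[Chapter~6]{Wehrheim} for these exponents. There is $\kappa_1>0$ such that, for every smooth connection $A$ on $\overline{\D_4}$ with $\|B\|_{L^2(\D_4)}\leq\kappa_1$, there exists $g\in H^2(\D_4;G)$ for which $\tilde A=g\cdot A$ satisfies
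\begin{equation}
\label{EqUhl}
  \dv\tilde A=0,\qquad x^i\tilde A_i=0\ \text{on }\pa\D_4,\qquad \|\tilde A\|_{H^1(\D_4)}\leq C\|B\|_{L^2(\D_4)}.
\end{equation}
Elliptic regularity for $\Delta g=\dv(gA)-\tilde A_i\pa_ig$ shows that $g$ is smooth in $\D_4$. Multiplying by a constant, we normalize $g(0)=1$.

\begin{lemma}[Convergence in the Coulomb gauge]
\label{LemmaUhl}
Let $\kappa_1$ be small enough. Let $s_n$ be gauge convergent near $\overline{\D_4}$, with $\|B_n\|_{L^2(\D_4)}\leq\kappa_1$, and let $g_n$ be as above. Then $g_n$ converges uniformly, and $g_n\cdot s_n$ converges in $H^1\times H^1\times L^2\times L^2$ on $\D_3$.
\end{lemma}
\begin{proof}
Let $k_n$ be the gauge transformations from Definition~\ref{DefGC} on a small disc $O$. Then $h_n=g_nk_n^{-1}$ satisfies
\begin{equation}
\label{EqTransition}
  \dd h_n=h_n(k_n\cdot A_n)-\tilde A_nh_n,
\end{equation}
so it is bounded in $W^{1,4}(O\cap\D_4)$. Covering $\overline{\D_4}$ by such discs, we see that $(g_n)$ is precompact in the uniform topology. Also $(\tilde A_n)$ is bounded in $H^1(\D_4)$.

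Let $(g,\tilde A)$ and $(g',\tilde A')$ be two subsequential limits, uniform in the first entry and weak in the second. Passing to the limit in \eqref{EqTransition}, we find that $w=g'g^{-1}$ lies in $W^{1,4}(\D_4)$ and satisfies $\dd w=w\tilde A-\tilde A'w$. By \eqref{EqUhl}, the matrix entries of $\tilde A$ and $\tilde A'$ are $L^2$-orthogonal to all gradients. So if $w_0$ is the mean of $w$, then, for the Hilbert--Schmidt inner product,
\[
  \|\dd w\|_{L^2}^2=\int\la\dd w,(w-w_0)\tilde A-\tilde A'(w-w_0)\ra\leq C\kappa_1\|\dd w\|_{L^2}\|w-w_0\|_{L^4}\leq C\kappa_1\|\dd w\|_{L^2}^2.
\]
Thus $w\equiv w(0)=1$, and the two limits agree.

Hence the full sequence $g_n$ converges uniformly, and $\tilde A_n$ converges weakly in $H^1$ and strongly in $L^4$. It follows that $\tilde\sF_n=\Ad(g_n)\sF_n$ converges in $L^2$ and $\tilde\Phi_n$ converges in $L^4$. Therefore
\[
  \curl\tilde A_n=\tilde B_n-[\tilde A_{n,1},\tilde A_{n,2}],\qquad \nabla\tilde\Phi_n=\tilde\Psi_n-[\tilde A_n,\tilde\Phi_n]
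\]
converge in $L^2$. Since $\dv\tilde A_n=0$, the interior elliptic estimate finishes the proof.
\end{proof}

\begin{prop}[One time step]
\label{PropStep}
There is $\kappa_2>0$ such that the following holds for all $\tau_*\geq1$. Let $s$ be a smooth state near $\overline{\D_4}$ which satisfies the Gauss law and
\[
  \|\sF\|_{L^2(\D_4)}+\|\Phi\|_{L^4(\D_4)}\leq\kappa_2.
\]
Then there is a smooth solution in the temporal gauge on $\{0\leq\tau-\tau_*\leq1,\ |x|\leq2-(\tau-\tau_*)\}$ with state $s$ at time $\tau_*$. For a gauge convergent sequence of such states, the solutions are gauge convergent on $[\tau_*,\tau_*+1]\times\D_1$.
\end{prop}
\begin{proof}
In the gauge \eqref{EqUhl}, the state $g\cdot s=(\tilde A,\tilde\Phi,\tilde E,\tilde\Pi)$ has size $O(\kappa_2)$ in $H^1\times H^1\times L^2\times L^2$. Let $\chi\in C_c^\infty(\D_3)$ be $1$ on $\D_2$. We solve \eqref{EqReduced} with
\[
  u(\tau_*)=\chi\,(\tilde A,0,\tilde\Phi),\qquad \pa_\tau u(\tau_*)=\chi\,(\tilde E,0,\tilde\Pi-\tau_*^{-1}\tilde\Phi)
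\]
in the space $\mathcal Y=C_\tau H^1_x\cap C^1_\tau L^2_x\cap L^2_\tau L^\infty_x$ over $[\tau_*,\tau_*+1]\times\R^2$. Uniformly in $\tau_*\geq1$,
\[
  \|u\|_{\mathcal Y}\leq C\bigl(\|u(\tau_*)\|_{H^1}+\|\pa_\tau u(\tau_*)\|_{L^2}+\|Pu\|_{L^1_\tau L^2_x}\bigr).
\]
Indeed, $P$ differs from the flat wave operator by lower order terms with bounded coefficients, so the first two norms are controlled by the energy estimate. The third is then controlled by the Strichartz estimate $\|e^{i\tau\Lambda}f\|_{L^6(\R^{1+2})}\leq C\|f\|_{\dot H^{1/2}}$ \cite{Strichartz}, Duhamel's formula, and the embedding $W^{1/2,6}\subset L^\infty$.

The maps $N_2$ and $N_3$ are bounded from $\mathcal Y$ to $L^1_\tau L^2_x$, by H\"older's inequality and $H^1\subset L^6$. For small $\kappa_2$ we thus obtain a solution $u\in\mathcal Y$ which depends analytically on its Cauchy data. It is smooth by Remark~\ref{RmkTransl}.

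On $\{\tau_*\}\times\D_2$ we have $\cG=0$ by the choice of data, and $\pa_\tau\cG=0$ by the Gauss law and the $\tau$-component of \eqref{EqReduced0}. By \eqref{EqG}, $\cG$ vanishes in the cone. As before, $(g^{-1}h)\cdot\tilde\cA$ is the desired solution, where $\tilde\cA$ has coefficients $u$, and $\pa_\tau h=hA_\tau$, $h(\tau_*)=1$. The last claim follows from Lemma~\ref{LemmaUhl}, the continuous dependence of $u\in\mathcal Y$ on its data, and \eqref{EqH}.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmIDet}}

Let $(d_n)$ be a Cauchy sequence of smooth data, possibly constant, and let $R\geq1$.

\pfstep{Existence and convergence.} By Corollary~\ref{CorLocal}, the solutions exist on $[0,\tau_0]\times\D_R$ for some $\tau_0\in(0,1)$ independent of $n$. They are gauge convergent for $\tau>0$, and $\tau^\gamma\sF_n$ converges in $C([0,\tau_0];L^2(\D_R))$. Put
\[
  L_0=\sup_n\|\sF_n(\tau_0)\|_{L^2(\D_R)},\qquad L_1=RL_0+\sup_n\int_0^{\tau_0}\|\sF_n\|_{L^2(\D_R)}\,\dd\tau.
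\]
For $\lambda\in(0,\tau_0]$ to be fixed, let $\tau_j=\tau_0+j\lambda$ and $R_j=R-5j\lambda$.

Suppose that $R_j\geq1$, that the solutions exist on $[0,\tau_j]\times\D_{R_j}$ with $\|\sF_n(\tau)\|_{L^2(\D_{R_j})}\leq L_0$ for $\tau_0\leq\tau\leq\tau_j$, and that their states at $\tau_j$ are gauge convergent. Then $\|\Phi_n(\tau_j)\|_{L^2(\D_{R_j})}\leq L_1$ by \eqref{EqTemporal}. Since $|\nabla|\Phi||\leq|\Psi|$, the Sobolev inequality gives $\|\Phi_n(\tau_j)\|_{L^4(\D_{R_j})}\leq C_0(L_0+L_1)$ with an absolute constant $C_0$. We fix $\lambda$, independently of $j$ and $n$, so that
\[
  \lambda L_0+\lambda^{1/2}C_0(L_0+L_1)\leq\kappa_2.
\]
After the rescaling \eqref{EqScale} around any $x_0$ with $|x_0|\leq R_{j+1}$, Proposition~\ref{PropStep} applies with $\tau_*=\tau_j/\lambda\geq1$. Patching, we extend the solutions to the cone
\[
  \{\tau_j\leq\tau\leq\tau_{j+1},\ |x|\leq R_{j+1}+2\lambda-(\tau-\tau_j)\}.
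\]
The extensions are smooth across $\tau_j$, since \eqref{EqYM} and \eqref{EqTemporal} determine all $\tau$-derivatives from the state. The bound by $L_0$ persists by Lemma~\ref{LemmaEnergy}, and the extensions are gauge convergent on $[\tau_j,\tau_{j+1}]\times\D_{R_{j+1}+\lambda}$. This completes the inductive step.

As $R$ is arbitrary, Lemma~\ref{LemmaEnergy} yields unique global solutions, and $\tau^\gamma\sF_n$ converges in $C([0,\infty);L^2_\loc)$. A map which sends Cauchy sequences to convergent sequences extends continuously to the completion.

The states are gauge convergent at every positive time. Applying the rescaled Proposition~\ref{PropStep} from a slightly earlier time, we get gauge convergence in a full neighborhood of any given point. Convergence in $C_\tau H^1_x\cap C^1_\tau L^2_x$ allows us to pass to the limit in every term of the Yang--Mills equations. This proves part~\eqref{ItDetGauge}.

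\pfstep{The estimate \eqref{EqIDet}.} By continuity it suffices to consider smooth data. Apply Corollary~\ref{CorLocal} on $\D_{2R}$ with $M=1+\|d\|_{2R+1}$. This gives \eqref{EqIDet} for $\tau\leq\tau_0=cM^{-2}$. For $\tau_0\leq\tau\leq R$, Lemma~\ref{LemmaEnergy} gives $\|\sF(\tau)\|_{L^2(\D_R)}\leq\|\sF(\tau_0)\|_{L^2(\D_{2R})}\leq C_RM^C$. In this range, $\|\cM_\tau(B_0,\Pi_0)\|_{L^2(\D_R)}$ and $\tau^{4\gamma-1}$ obey bounds of the same form. \qed

\section{Wilson lines and the convergence of the data}
\label{SW}

We now show that the data \eqref{EqIData} converge in $\cD^{\beta,\delta}$. The fields $\alpha^n$ are not Gaussian. We use instead that they are martingales in $z$, and that they are independent of each other. We abbreviate $L^p(\Omega;X)$ by $L^pX$, and always take $2\leq p<\infty$. Constants may depend on $p$ and $R$, but not on $\eps$ or $z$.

\subsection{A single nucleus}

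We drop the index $n$. For $\eps>0$, $W_\eps$ is a Wiener process in the Hilbert algebra of matrix-valued $H^s$ functions on $\D_R$, for all $s\geq2$ and $R$. The linear equation \eqref{EqIWilson} can be solved in these spaces \cite{DPZ}. Hence $U_\eps$ is smooth in $x$, with moments of all orders. Let $\alpha_{\eps,i}(z,x)=U_\eps^{-1}\pa_iU_\eps$. The chain rule gives $\dd_z\alpha_{\eps,i}=\Ad(U_\eps^{-1})\circ\dd_z\pa_iW_\eps$. The It\^o correction is a multiple of $\Ad(U_\eps^{-1})\sum_a[T_a,T_a]=0$. Thus
\begin{equation}
\label{EqAlpha}
  \alpha_{\eps,i}(z,x)=\int_0^z\Ad\bigl(U_\eps(z',x)^{-1}\bigr)\,\dd_{z'}\pa_iW_\eps(z',x)
\end{equation}
as an It\^o integral. This is the rigorous form of a formula familiar from \cite{JKMW,FFH}.

In the following, $o(1)$ refers to the limit $\eps,\eps'\to0$, where the regularizations indexed by $\eps$ and $\eps'$ may use different functions $\varphi$.

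\begin{lemma}[H\"older regularity]
\label{LemmaWilson}
For $0<a<1$, we have $\|U_\eps(z)\|_{L^pC^a(\D_R)}\leq C$ and $\|U_\eps(z)-U_{\eps'}(z)\|_{L^pC^a(\D_R)}=o(1)$, uniformly in $z$. The same statements hold for $\alpha_\eps(z)$ in $L^pC^{-\beta}(\D_R)$, for every $\beta\in(0,\frac12)$.
\end{lemma}
\begin{proof}
For real $v\in L^2(\R^2)$, let $U[v]$ be the Wilson line driven by the Brownian motion $\xi_v=\int v\xi$. In It\^o form,
\[
  \dd U[v]=(\dd\xi_v)U[v]+\tfrac12\|v\|_{L^2}^2\sum\nolimits_aT_a^2\,U[v]\,\dd z.
\]
As $U[v]$ is unitary, the Burkholder--Davis--Gundy (BDG) and Gr\"onwall inequalities give $\|U[v](z)-U[v'](z)\|_{L^p(\Omega)}\leq C\|v-v'\|_{L^2}$ for $v,v'$ in a bounded set. Now $U_\eps(z,x)=U[v_{\eps,x}](z)$ with $v_{\eps,x}=\mu K_\eps(x-\cdot)$. By Plancherel's theorem, $\|v_{\eps,x}\|_{L^2}\leq C$ and
\[
  \|v_{\eps,x}-v_{\eps,x'}\|_{L^2}\leq C_{a}|x-x'|^{a}\quad\text{for all }0<a<1,\qquad \sup_x\|v_{\eps,x}-v_{\eps',x}\|_{L^2}=o(1).
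\]
So the increments of $U_\eps$ are $O(|x-x'|^a)$ in $L^p(\Omega)$. Interpolating between the two bounds, those of $U_\eps-U_{\eps'}$ are $o(1)|x-x'|^a$. Since $a<1$ and $p$ are arbitrary, Kolmogorov's criterion proves the claims for $U_\eps$. Those for $\alpha_\eps=U_\eps^*\nabla U_\eps$ follow from \eqref{EqP1}.
\end{proof}

Pathwise, the limit of $\alpha_\eps$ can only be tested against functions of positive regularity. The martingale structure allows test functions which are almost one derivative rougher. For a random smooth function $Y$, let $[Y]_b=[Y]_{b,p,R}$ be the best constant in the inequality
\[
  \Bigl\|\int Yf\,\dd x\Bigr\|_{L^p(\Omega)}\leq[Y]_b\,\|f\|_{H^{-b}}
\]
for deterministic $f\in C_c^\infty(\D_R;\mathbb C)$.

\begin{lemma}[Rough test functions]
\label{LemmaTest}
Let $0<b<1$. If $f(z)$ is a continuous adapted process of smooth $\fg$-valued functions supported in $\D_R$, then
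\begin{equation}
\label{EqTest}
  \Bigl\|\int_0^z\!\int\la f(z',x),\dd_{z'}\alpha_{\eps,i}(z',x)\ra\,\dd x\Bigr\|_{L^p(\Omega)}\leq C\sup_{z'}\|f(z')\|_{L^{2p}H^{-b}}.
\end{equation}
Moreover, $[\alpha_\eps(z)]_b\leq C$ and $[\alpha_\eps(z)-\alpha_{\eps'}(z)]_b=o(1)$.
\end{lemma}
\begin{proof}
By \eqref{EqAlpha}, the stochastic integral equals $\int_0^z\la\psi_\eps,\dd\xi\ra_{L^2}$, where
\[
  \psi_\eps=-\mu\,\pa_iK_\eps*\bigl(\Ad(U_\eps)f\bigr).
\]
Convolution with $\pa_iK_\eps$ is uniformly bounded from $H^{-b}$ to $L^2$. For $b<a<1$, \eqref{EqP1} thus gives $\|\psi_\eps\|_{L^2}\leq C\|U_\eps\|^2_{C^a(\D_{R+1})}\|f\|_{H^{-b}}$. The BDG, Minkowski, and H\"older inequalities and Lemma~\ref{LemmaWilson} now imply \eqref{EqTest}. Taking $f$ deterministic and independent of $z$ gives $[\alpha_\eps(z)]_b\leq C$.

For the difference, apply the same argument to $\psi_\eps-\psi_{\eps'}$. Here we use Lemma~\ref{LemmaWilson} for $U_\eps-U_{\eps'}$, and the fact that convolution with $\pa_i(K_\eps-K_{\eps'})$ has norm $o(1)$ from $H^{-b}$ to $L^2$, since $b<1$.
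\end{proof}

\subsection{Products of independent fields}

\begin{lemma}[Independent factors]
\label{LemmaProduct}
Let $Y$ and $f$ be independent random smooth functions, with $f$ compactly supported in $\D_R$. Let $b,s\in(0,1)$ with $b+s>1$. Then
\begin{equation}
\label{EqProduct}
  \Bigl\|\int Yf\,\dd x\Bigr\|_{L^p(\Omega)}\leq[Y]_b\|f\|_{L^pH^{-b}},\qquad
  \|Yf\|_{L^pH^{-s}}\leq C[Y]_b\|f\|_{L^pH^{1-b-s}}.
\end{equation}
\end{lemma}
\begin{proof}
By conditioning on $f$, we may assume that it is deterministic. The first bound is then the definition of $[Y]_b$. Applying it to $e^{-ik\cdot x}f$ and using Minkowski's inequality, we find
\[
  \|Yf\|_{L^pH^{-s}}^2\leq C\int\la k\ra^{-2s}\|\widehat{Yf}(k)\|_{L^p(\Omega)}^2\,\dd k\leq C[Y]_b^2\iint\la k\ra^{-2s}\la l-k\ra^{-2b}|\hat f(l)|^2\,\dd l\,\dd k.
\]
For $b,s<1<b+s$, the integral in $k$ is at most $C\la l\ra^{2-2b-2s}$.
\end{proof}

\begin{prop}[Convergence of the data]
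\label{PropData}
Let $d_\eps$ be given by \eqref{EqIData}. For all $0<\beta<\delta<\frac12$ and $p,R<\infty$, we have $\EE\|d_\eps\|_R^p\leq C$ and $\EE\|d_\eps-d_{\eps'}\|_R^p=o(1)$.
\end{prop}
\begin{proof}
The component $A_0$ is covered by Lemma~\ref{LemmaWilson}. The other two are linear combinations of products of a component of $\alpha^1_\eps$ and a component of $\alpha^2_\eps$. For a cutoff function $\chi$, Lemma~\ref{LemmaProduct} with $s=\delta$ and $b=1-\delta/2$ gives
\[
  \|\chi\alpha^1_\eps\alpha^2_\eps\|_{L^pH^{-\delta}}\leq C[\alpha^1_\eps]_b\,\|\chi\alpha^2_\eps\|_{L^pH^{-\delta/2}}.
\]
This is bounded by Lemmas~\ref{LemmaWilson} and \ref{LemmaTest}, since $C^{-\delta/4}_\loc\subset H^{-\delta/2}_\loc$. The same estimate applied to $(\alpha^1_\eps-\alpha^1_{\eps'})\alpha^2_\eps$ and $\alpha^1_{\eps'}(\alpha^2_\eps-\alpha^2_{\eps'})$ gives $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmILimit}]
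We may assume $\gamma<\frac12$, and choose $0<\beta<\delta<\gamma$. By Proposition~\ref{PropData}, $d_\eps$ converges in probability in $\cD^{\beta,\delta}$ to a limit $d$ which does not depend on $\varphi$. Let $\sF$ be the field which Theorem~\ref{ThmIDet} assigns to $d$. By continuity, $\tau^\gamma\sF_\eps\to\tau^\gamma\sF$ in probability in $C([0,R];L^2(\D_R))$. By \eqref{EqIDet} and Proposition~\ref{PropData}, all moments of the norms are bounded uniformly in $\eps$. The convergence therefore holds in every $L^p(\Omega)$. The last statement follows from Theorem~\ref{ThmIDet}\eqref{ItDetGauge}.
\end{proof}

\section{The energy density at early times}
\label{SA}

In this section we prove Theorem~\ref{ThmIEarly}. Part~\eqref{ItLin} follows from \eqref{EqIDet} and Proposition~\ref{PropData} by taking $\gamma$ small. Put $e^{\rm lin}=\frac12|\cM_\tau(B_0,\Pi_0)|^2$. Using both terms in \eqref{EqIDet}, we also get
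\begin{equation}
\label{EqELin}
  \|e(\tau)-e^{\rm lin}(\tau)\|_{L^pL^1(\D_R)}\leq C\tau^{1-5\gamma}.
\end{equation}
It thus suffices to prove parts \eqref{ItLLN} and \eqref{ItMean} for $e^{\rm lin}$. For fixed $\tau$, this is the limit in $L^pL^1(\D_R)$ of the corresponding quantities $e^{\rm lin}_\eps$, by \eqref{EqMSymbol} and Proposition~\ref{PropData}.

Since the limit does not depend on $\varphi$, we take $\varphi$, here and in \S\ref{SF}, to be the Fourier transform of a smooth radial probability density supported in $\D_1$. Then, uniformly in $\eps$,
\begin{equation}
\label{EqKBound}
  |\nabla K_\eps(x)|\leq C|x|^{-1}e^{-m|x|/2}.
\end{equation}

\subsection{An It\^o decomposition}

For distinct $\omega,\omega'\in\Sph^1$, write $y=x+\tau\omega$, $y'=x+\tau\omega'$, $r=|y-y'|$, and $\ell=1+|\log r|$. By \eqref{EqIM} and \eqref{EqIData},
\begin{equation}
\label{EqEQ}
  e_\eps^{\rm lin}(\tau,x)=\frac12\iint(1+\omega\cdot\omega')\,\cQ(X^1,X^2)\,\dd\omega\,\dd\omega',\qquad X^n_{ij}=\alpha^n_i(y)\otimes\alpha^n_j(y').
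\end{equation}
Here $\cQ$ is the bilinear form
\[
  \cQ(X^1,X^2)=(\delta_{ik}\delta_{jl}+\epsilon_{ik}\epsilon_{jl})\,q(X^1_{ij},X^2_{kl}),\qquad q(v\otimes v',w\otimes w')=\la[v,w],[v',w']\ra.
\]
Let $I=\sum_aT_a\otimes T_a$, so that $q(I,I)=c_\fg$. Since $\epsilon_{ik}\epsilon_{jl}=\delta_{ij}\delta_{kl}-\delta_{il}\delta_{kj}$, we have
\begin{equation}
\label{EqQSym}
  \cQ(\Gamma I,\Gamma'I)=c_\fg\tr\Gamma\,\tr\Gamma'\qquad\text{for symmetric $2\times2$ matrices }\Gamma,\Gamma'.
\end{equation}

It\^o's formula and \eqref{EqAlpha} give $X^n_{ij}=\Gamma^n_{\eps,ij}V^n+Z^n_{ij}$, where
\begin{align*}
  \Gamma^n_{\eps,ij}&=\int\pa_iK_\eps(y-w)\,\pa_jK_\eps(y'-w)\,\mu_n(w)^2\,\dd w,\\
  V^n&=\int_0^1\bigl(\Ad(U^n(z,y)^{-1})\otimes\Ad(U^n(z,y')^{-1})\bigr)I\,\dd z,\\
  Z^n_{ij}&=\int_0^1\alpha_i^n(z,y)\otimes\dd_z\alpha^n_j(z,y')+\int_0^1\dd_z\alpha_i^n(z,y)\otimes\alpha^n_j(z,y').
\end{align*}
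We regard these as functions of $x$. The estimates below are uniform in $\eps,\tau,\omega,\omega'$.

By \eqref{EqKBound}, $|\Gamma^n_\eps|\leq C\ell$, and $\Gamma_\eps^n$ converges as $\eps\to0$ to the same expression $\Gamma^n$ with $K$ in place of $K_\eps$. The function $V^n$ is bounded. Since $I$ is $\Ad$-invariant, Lemma~\ref{LemmaWilson} gives $\|V^n-I\|_{L^pL^\infty(\D_R)}\leq Cr^a$ for every $0<a<1$. Thus
\begin{equation}
\label{EqV}
  \|\cQ(\Gamma^1_\eps V^1,\Gamma^2_\eps V^2)-\cQ(\Gamma^1_\eps I,\Gamma^2_\eps I)\|_{L^pL^\infty(\D_R)}\leq C\ell^2r^a\leq C\tau^\theta
\end{equation}
if $0<\theta<a$. The martingale terms contain no logarithms:

\begin{lemma}[Martingale terms]
\label{LemmaZ}
We have $\EE Z^n=0$ and $[Z^n]_{3/4}\leq C$. For $f\in C_c^\infty(\R^2)$,
\begin{equation}
\label{EqZ}
  \Bigl\|\int f\bigl(\cQ(X^1,X^2)-\cQ(\Gamma^1_\eps V^1,\Gamma^2_\eps V^2)\bigr)\dd x\Bigr\|_{L^p(\Omega)}\leq C\ell.
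\end{equation}
\end{lemma}
\begin{proof}
For $\eps>0$, $Z^n$ is the final value of a square integrable martingale starting at $0$, so $\EE Z^n=0$. Let $f$ be deterministic. After a translation in $x$, each of the two terms of $\int Z^nf$ has the form \eqref{EqTest}, with the adapted process given by $f$ times a translate of a component of $\alpha^n(z)$. By Lemma~\ref{LemmaProduct} with $b=s=\frac78$, the norm of this process in $L^{2p}H^{-7/8}$ is at most $C\|f\|_{H^{-3/4}}$. Hence \eqref{EqTest} gives $[Z^n]_{3/4}\leq C$.

Lemma~\ref{LemmaProduct} with $b=s=\frac34$ now shows that $\|fZ^n\|_{L^pH^{-3/4}}\leq C$ for fixed $f$. The difference in \eqref{EqZ} is
\[
  \cQ(Z^1,Z^2)+\cQ(Z^1,\Gamma^2_\eps V^2)+\cQ(\Gamma^1_\eps V^1,Z^2).
\]
In each term the two factors are independent. The first bound in \eqref{EqProduct} shows that the first term contributes at most $C$, and the other two at most $C\ell$.
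\end{proof}

\subsection{Proof of Theorem~\ref{ThmIEarly}}

It remains to evaluate the contribution of the deterministic matrices $\Gamma^n$.

\pfstep{Part \eqref{ItLLN}.} Put $\ell_0=1+|\log|\omega-\omega'||$. All powers of $\ell_0$ are integrable, and $\ell\leq|\log\tau|+\ell_0$. Insert \eqref{EqV} and \eqref{EqZ} into \eqref{EqEQ} and let $\eps\to0$, using dominated convergence in the main term. Up to an error of size $O(|\log\tau|)$ in $L^p(\Omega)$, we find that $\int fe^{\rm lin}\,\dd x$ equals
\begin{equation}
\label{EqMain}
  \frac12\int f\iint(1+\omega\cdot\omega')\,\cQ(\Gamma^1I,\Gamma^2I)\,\dd\omega\,\dd\omega'\,\dd x.
\end{equation}
In the integral defining $\Gamma^n$, the regions $|w-y|<2r$ and $|w-y|>2$ contribute $O(1)$. In between, we use $\pa_iK(v)=-v_i/(2\pi|v|^2)+O(1)$ and the Lipschitz continuity of $\mu_n^2$. With $v=y-w$, the integrand there is
\[
  \frac{\mu_n(y)^2}{4\pi^2}\frac{v_iv_j}{|v|^4}+O\bigl(|v|^{-1}+r|v|^{-3}\bigr).
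\]
Therefore
\[
  \Gamma^n_{ij}=\frac{\delta_{ij}}{4\pi}\mu_n(y)^2\log\frac1r+O(1)=\frac{\delta_{ij}}{4\pi}\mu_n(x)^2\log\frac1\tau+O(\ell_0).
\]
By \eqref{EqQSym}, the expression \eqref{EqMain} is $\frac{c_\fg}{8\pi^2}\log^2\tau\int f\mu_1^2\mu_2^2+O(|\log\tau|)$, as claimed.

\pfstep{Part \eqref{ItMean}.} By translation invariance, $\EE e(\tau,\cdot)$ is constant. Since $\EE Z^n=0$ and the nuclei are independent, the terms in \eqref{EqEQ} which contain $Z^1$ or $Z^2$ have mean zero. By \eqref{EqELin} and \eqref{EqV}, $\EE e(\tau)$ is thus given by \eqref{EqMain}, with $\int f=1$, up to $O(\tau^\theta)$.

Now $\Gamma^n_{ij}=-\mu_n^2\pa_i\pa_j(K*K)(y-y')$ is symmetric. We have $2\pi K(x)=\log\frac{2}{m|x|}-\gamma_{\rm E}+O(|x|)$ and $(K*K)(x)=(4\pi m^2)^{-1}+O(|x|)$. Let $\vartheta$ be the angle between $\omega$ and $\omega'$, so that $r=2\tau|\sin(\vartheta/2)|$. Then
\[
  \tr\Gamma^n=\mu_n^2(K-m^2K*K)(y-y')=\frac{\mu_n^2}{2\pi}\Bigl(\log\frac{2}{m\tau}-\gamma_{\rm E}+\zeta(\vartheta)-\frac12\Bigr)+O(r),
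\]
where $\zeta(\vartheta)=-\log|2\sin(\vartheta/2)|=\sum_{j\geq1}j^{-1}\cos j\vartheta$. With respect to the probability measure $(1+\cos\vartheta)\,\dd\vartheta/2\pi$, the function $\zeta$ has mean $\frac12$ and second moment
\[
  \frac12\sum_{j\geq1}\frac1{j^2}+\frac12\sum_{j\geq1}\frac1{j(j+1)}=\frac{\pi^2}{12}+\frac12.
\]
Its variance is thus $(\pi^2+3)/12$, and the claim follows from \eqref{EqQSym}. \qed

\section{Free streaming at late times}
\label{SF}

The proof of Theorem~\ref{ThmILate} rests on the conservation law associated with dilations. Conformal identities of this kind were used by Glassey and Strauss \cite{GS} to show that finite energy Yang--Mills fields concentrate near the light cone. In our setting the dilation charge vanishes, because all of the field originates at $\tau=0$. This yields a bound for the pressure \emph{relative} to the energy.

\begin{prop}[Late time asymptotics]
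\label{PropLate}
Let $\sF\not\equiv0$ be the field associated with some $d\in\cD^{\beta,\delta}$. Suppose that, for some $c>0$ and all large $R$,
\begin{equation}
\label{EqTail}
  \Theta(R):=\sup_{\tau>0}\int_{|x|>R+\tau}e(\tau,x)\,\dd x\leq Ce^{-cR}.
\end{equation}
Then the conclusions of Theorem~\ref{ThmILate} hold.
\end{prop}
\begin{proof}
The identities \eqref{EqCons} are linear in quadratic expressions in $\sF$. By Theorem~\ref{ThmIDet} they therefore hold for $\sF$ in the sense of distributions on $\tau>0$. By \eqref{EqTail}, we may test them against $1$ and $x^i$. With $\cP=\int p_L\,\dd x$ and $\cV=\int x^iS_i\,\dd x$, this gives
\begin{equation}
\label{EqLateODE}
  (\tau\cE)'=-\cP,\qquad (\tau\cV)'=\tau(\cE-\cP)=(\tau^2\cE)'.
\end{equation}
As $\tau\to0$, we have $\int\la x\ra e\,\dd x=O(\tau^{-2\gamma})$ with $2\gamma<1$, by \eqref{EqIDet} and \eqref{EqTail}. So $\tau\cV$ and $\tau^2\cE$ tend to $0$, and hence
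\begin{equation}
\label{EqSumRule}
  \tau\cE(\tau)=\int x^iS_i(\tau,x)\,\dd x.
\end{equation}
Moreover, $\tau^2\cE$ is nondecreasing by \eqref{EqLateODE}. Since $\sF\not\equiv0$, we have $\cE(\tau)\geq c'\tau^{-2}$ for some $c'>0$ and all large $\tau$.

Let $R=C_1\log\tau$ with $C_1$ large. For large $\tau$,
\[
  \int_{|x|>\tau+R}|x|\,e\,\dd x\leq(\tau+R)\Theta(R)+\int_R^\infty\Theta(R')\,\dd R'\leq\tau^{-3}\leq\cE(\tau).
\]
So \eqref{EqSumRule} implies $(\tau-1)\cE\leq(\tau+R)\int|S|\,\dd x$, and therefore $\int(e-|S|)\,\dd x\leq\tau^{-1}(R+1)\cE$. By \eqref{EqDominant}, $p_L^2\leq2e(e-|S|)$. The Cauchy--Schwarz inequality now gives
\[
  \int|p_L|\,\dd x\leq\sqrt{2\tau^{-1}(R+1)}\;\cE,
\]
which is the claimed bound for the pressure. Finally, \eqref{EqLateODE} yields
\[
  \Bigl|\frac{\dd}{\dd\tau}\log(\tau\cE)\Bigr|=\frac{|\cP|}{\tau\cE}\leq C\tau^{-3/2}\sqrt{\log\tau}.
\]
Thus $\log(\tau\cE)$ converges to a finite limit at the stated rate.
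\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmILate}]
We check the hypotheses of Proposition~\ref{PropLate}. Choose $f\in C_c^\infty$ with $\int f\mu_1^2\mu_2^2>0$. Since $c_\fg>0$, Theorem~\ref{ThmIEarly}\eqref{ItLLN} shows that $\int fe(\tau)\to\infty$ in probability as $\tau\to0$. So $\sF\not\equiv0$ almost surely.

For $|x|$ large, \eqref{EqAlpha}, the It\^o isometry, and \eqref{EqKBound} give $\EE|\alpha^n_\eps(x)|^2\leq Ce^{-m|x|}$, uniformly in $\eps$. By independence, the initial energy density satisfies $\EE e_\eps(0,x)\leq Ce^{-2m|x|}$. Integrating the first identity in \eqref{EqCons} over $\{R+\tau\leq|x|\leq R'-\tau\}$ and letting $R'\to\infty$, we get
\[
  \int_{|x|>R+\tau}e_\eps(\tau,x)\,\dd x\leq\int_{|x|>R}e_\eps(0,x)\,\dd x\qquad\text{for all }\tau>0.
\]
We pass to a sequence $\eps\to0$ along which $\sF_\eps$ converges almost surely. Fatou's lemma then gives $\EE\,\Theta(R)\leq Ce^{-mR}$ for large $R$. Hence $\sum_{j\geq j_0}e^{mj/2}\Theta(j)$ is almost surely finite for some $j_0$. As $\Theta$ is nonincreasing, \eqref{EqTail} holds almost surely.
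\end{proof}

\end{document}
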